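\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\rr{\mathbb R}
\def\i{{\rm i}}
\def\e{{\rm e}}
\def\p{\partial}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\sj{\mathsf j}
\def\dv{d{\rm v}}
\def\coinf{C_0^\infty}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\dist{{\rm dist}}
\def\supp{{\rm supp}\,}

\begin{document}
\title[Asymptotic completeness on rotating black holes]{Asymptotic completeness for Klein-Gordon equations on rotating black holes with arbitrary non-superradiant trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform energy bounds and asymptotic completeness for Klein-Gordon equations on a general class of stationary axisymmetric black hole exteriors. The metric need not be separable or close to a separable one, and the angular momentum of the field is not fixed. The only hypothesis on null geodesics is that the superradiant ones are not trapped.

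We show that the dynamics is bounded and complete, modulo a finite dimensional space of growing and decaying solutions, if and only if there is no real resonance. This condition is automatic for all but finitely many angular momenta.

Together with known mode stability theorems, this gives asymptotic completeness on every rotating subextremal Kerr-de Sitter space-time, and on $C^1$-small circular perturbations of these and of the Kerr space-times.
\end{abstract}
\maketitle

\section{Introduction}
We study the behavior for large times of the solutions of
\begin{equation}\label{kg}
L\psi:=w(\p_t+\Omega\p_\varphi)^2\psi+h\psi=0 \quad\hbox{on }\rr\times X.
\end{equation}
Here $X$ is a manifold with finitely many ends and a circle action generated by $\p_\varphi$, $h\geq0$ is an elliptic operator of second order, and $w>0$, $\Omega$ are functions on $X$. All coefficients are invariant under the action.

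The Klein-Gordon equation $(\Box+\mu^2)\phi=0$ takes this form on any space-time with a stationary, axisymmetric, \emph{circular} metric
\begin{equation}\label{metric}
-\mathsf N^2dt^2+\mathsf g(dx-\Omega\p_\varphi\,dt,\ dx-\Omega\p_\varphi\,dt),
\end{equation}
where $\mathsf g$ is a Riemannian metric on $X$. An end $X_j$ is then a horizon or a spatial infinity, and the limit $\Omega_j$ of $\Omega$ is its angular velocity. The Kerr and Kerr-de Sitter metrics are the main examples.

On functions of angular momentum $m$, (\ref{kg}) describes a field coupled to the electric potential $k=m\Omega$. Georgescu, G\'erard and H\"afner \cite{GGH1} proved resolvent and propagation estimates for such equations when $k$ decays at infinity. The conserved energy then has a finite number of negative directions, and the generator is definitizable. For a rotating black hole $k$ has different limits in different ends, and this structure is lost. This is \emph{superradiance}. In \cite{GGH2} the same authors obtained asymptotic completeness on Kerr-de Sitter space-time for slow rotation and one fixed $m$. Our aim is a scattering theory with neither restriction, which does not depend on the special form of that metric.

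\subsection{Description of the main results}
Let $\cE$ be the space of Cauchy data with the positive, but not conserved, energy
\[
(\psi|h\psi)+\|w^{1/2}(\p_t+\Omega\p_\varphi)\psi\|^2,
\]
and let $\e^{\i tK}$ be the evolution on $\cE$. We make asymptotic assumptions (G) on the ends, and one global assumption:
\begin{center}
(NT) \ no trapped null geodesic has $\dfrac{\hbox{energy}}{\hbox{angular momentum}}\in\overline{\Omega(X)}$.
\end{center}
For Kerr and Kerr-de Sitter, $\overline{\Omega(X)}$ is the usual closed superradiant interval. Nothing is assumed about the other null geodesics. In particular they may be stably trapped, so that no local energy decay estimate with a finite loss of derivatives is available.

Our main result, Thm.\ \ref{main}, says that the absence of \emph{real resonances} in the modes $m\neq0$ is equivalent to the conjunction of the following three properties.
\begin{enumerate}
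\item[(a)] The non-real spectrum of $K$ consists of finitely many eigenvalues of finite algebraic multiplicity.
\item[(b)] On the complementary spectral subspace $\cE^{\rm c}$ one has
\[
\sup_{t\in\rr}\|\e^{\i tK}f\|_\cE\leq C\|f\|_\cE .
\]
\item[(c)] Each solution with data in $\cE^{\rm c}$ is asymptotic, as $t\to\pm\infty$, to a sum of profiles leaving through the ends. The maps from data to profiles are isomorphisms of $\cE^{\rm c}$ onto $L^2$.
\end{enumerate}
For $|m|\geq m_0$ there are neither real resonances nor non-real eigenvalues, and (b), (c) hold unconditionally. The whole question is thus reduced to finitely many $m$ and a compact set of frequencies. Some condition of this kind is needed, since Moschidis \cite{Mo} has produced real and growing modes on Kerr by adding short-range non-negative potentials.

Hypotheses (G) and (NT) hold on all rotating subextremal Kerr-de Sitter space-times, for every mass $\mu$. For $\mu^2\leq\sqrt2\Lambda$, Hintz's mode stability theorem \cite{Hi} then gives (b) and (c) on the whole energy space (Thm.\ \ref{kds}). This includes the wave equation and the conformal wave equation. The same conclusion holds on $C^1$-small circular perturbations of these metrics, and for the wave equation on such perturbations of Kerr.

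We do not treat extremal horizons, massive fields in an asymptotically flat end, or metrics which are not of the form (\ref{metric}).

\subsection{Methods}
That boundedness only requires the superradiant part of a solution to disperse is an idea of Dafermos and Rodnianski \cite{DR1}, who used it for $C^1$-small perturbations of Schwarzschild. Shlapentokh-Rothman and Tohaneanu \cite{ST} proved boundedness for $C^1$-small stationary axisymmetric perturbations of any subextremal Kerr metric. On Kerr itself, boundedness and scattering are due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS1,DRS2}. On Kerr-de Sitter, Mavrogiannis \cite{Ma} proved boundedness and Morawetz estimates under a mode stability assumption.

These works concern the Kerr(-de Sitter) family or its small perturbations. The abstract theory of \cite{GGH2}, like Bachelot's theory in one dimension \cite{Ba}, has no uniformity in $m$. To our knowledge the general criterion above is new, and so is completeness for all angular momenta on Kerr-de Sitter and on the perturbed metrics. Our energy degenerates at the horizons and our metrics are circular, so we do not claim to recover \cite{DR1,ST}.

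We divide the spectrum of the mode $m$ into a neighborhood of the range $J_m$ of $k$ and its complement. Near $J_m$ we prove a limiting absorption principle which is uniform in $m$, thresholds included. It combines the weighted multiplier of \cite{DR2} with the defect measure argument of Burq \cite{Bu}.

Away from $J_m$ we use no dispersion. There the spectrum is of definite type, in the language of Krein spaces, and a conserved energy is coercive uniformly in $m$. The two parts are separated by a functional calculus which commutes exactly with the dynamics. Trapped waves therefore produce no error terms. No continuity argument in the metric is needed, which is why growing modes can be allowed.

\subsection{Plan of the paper}
Sect.\ \ref{sec2} contains the hypotheses and the definition of the dynamics. In Sect.\ \ref{sec3} we prove estimates in the ends, and in Sect.\ \ref{sec4} resolvent estimates. Sect.\ \ref{sec5} is devoted to boundedness, and Sect.\ \ref{sec6} to completeness, to the converse statement and to perturbations. The Kerr and Kerr-de Sitter metrics are treated in Sect.\ \ref{sec7}. A uniqueness lemma is proved in the Appendix.

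\section{Some preparations}\label{sec2}
\subsection{Notations}
We write $(\cdot|\cdot)$ and $\|\cdot\|$ for the scalar product, antilinear on the left, and the norm of $L^2(X,\dv)$. We set $D_t=-\i\p_t$ and $\langle t\rangle=(1+t^2)^{1/2}$. The \emph{spectrum} of a tempered function of $t$ is the support of its Fourier transform. Constants do not depend on $m$, except in arguments where $m$ is fixed.

\subsection{Hypotheses}
Let $X$ be a connected manifold with a smooth circle action. We fix smooth invariant data: a density $\dv$, a Riemannian dual metric $G$, and real functions $w>0$, $\Omega$, $V$. We set $h=-{\rm div}(G\,d\,\cdot)+V$. Lengths of vectors and covectors are measured with $G$.

\begin{enumerate}
\item[(G1)] Outside a compact set, $X$ is a finite disjoint union of ends $X_j=[s_0,\infty[_s\times Y_j$, where $s_0>1$, $Y_j$ is compact and the circle acts on $Y_j$. On $X_j$ one has $\dv=ds\,dy$ and $G=\p_s^2+G_s$. Here $G_s$ is a dual metric on $Y_j$ such that, for a constant $\gamma>1$,
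\[
\p_sG_s\leq-\gamma s^{-1}G_s,\qquad G_s=O(s^{-2})\hbox{ in }C^1(Y_j).
\]
\item[(G2)] There are constants $\Omega_j$ such that on $X_j$
\begin{align*}
|w-1|+|\Omega-\Omega_j|(1+|\p_\varphi|)&\leq Cs^{-2},\\
|\p_sw|+|V|+|d\Omega|(1+|\p_\varphi|)&\leq Cs^{-3}.
\end{align*}
\item[(G3)] There is a smooth invariant function $\varrho>0$ with $\varrho\notin L^2$ and $h\varrho\geq0$.
\end{enumerate}
We refer to these hypotheses as (G). We extend $s$ to a smooth invariant function $s\geq1$ on $X$, with $s<s_0$ outside the ends. In the ends we write $|\nabla\psi|^2=G_s(d_y\bar\psi,d_y\psi)$ and $P=-{\rm div}_y(G_sd_y\,\cdot)$.

The \emph{null geodesics} are the null bicharacteristics of
\[
G(\xi,\xi)-w\big(\tau+\Omega\,\xi(\p_\varphi)\big)^2 .
\]
Their energy $\tau$ and angular momentum $\ell=-\xi(\p_\varphi)$ are conserved. A null geodesic is \emph{trapped} if it stays over a compact subset of $X$ for all $t\in\rr$.
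\begin{enumerate}
\item[(NT)] No null geodesic with $\ell\neq0$ and $\tau/\ell\in\overline{\Omega(X)}$ is trapped.
\end{enumerate}
Reversing time changes $\Omega$ into $-\Omega$ and preserves the hypotheses. We will therefore write proofs only for $t\to+\infty$ and $\Im z<0$.

\subsection{Klein-Gordon operators in energy spaces}
A function has \emph{mode} $m\in\mathbb Z$ if $\p_\varphi\psi=-\i m\psi$. For this mode we set
\[
k=m\Omega,\quad k_j=m\Omega_j,\quad J_m=\overline{k(X)},\quad \cD=\p_t-\i k,\quad p(z)=h-w(z-k)^2 .
\]
Thus $L=w\cD^2+h$, and $J_m$ is an interval of length at most $C|m|$. Since $|m\psi|\leq|\p_\varphi||d\psi|$, we have pointwise
\begin{equation}\label{point}
|dk||\psi|\leq Cs^{-3}|d\psi|\hbox{ on }X,\qquad |k-k_j||\psi|\leq Cs^{-2}|\nabla\psi|\hbox{ on }X_j .
\end{equation}

\begin{lemma}\label{hardy}
Let $\psi\in\coinf(X)$ have mode $m$. Then
\[
0\leq(\psi|h\psi)\leq C(\|d\psi\|^2+\|s^{-1}\psi\|^2).
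\]
If $m\neq0$, one also has $\|d\psi\|^2+\|s^{-1}\psi\|^2\leq C(\psi|h\psi)$.
\end{lemma}
\begin{proof}
The upper bound follows from (G2). We have
\begin{equation}\label{ground}
(\psi|h\psi)=\int\varrho^2|d(\psi/\varrho)|^2+\varrho^{-1}(h\varrho)|\psi|^2\geq0 .
\end{equation}
As $|m\psi|\leq|\p_\varphi|\,\varrho\,|d(\psi/\varrho)|$, this controls $\psi$ in $L^2(\{s\leq S\})$ for each $S$, if $m\neq0$. Moreover
\[
\|d\psi\|^2\leq(\psi|h\psi)+C\|s^{-3/2}\psi\|^2,\qquad
\|s^{-1}\psi\|^2\leq C\|d\psi\|^2+C\|\psi\|^2_{L^2(\{s\leq s_0+1\})},
\]
the second by Hardy's inequality in $s$. It remains to use $s^{-3}\leq S^{-1}s^{-2}$ on $\{s\geq S\}$, with $S$ large.
\end{proof}

The Cauchy data of $\psi$ are $u=(\psi,\pi)$, where $\pi=-\i\cD\psi$. Let $\cE_m$ be the completion of the $\coinf$ data of mode $m$ for the norm
\[
\|u\|_\cE^2=(\psi|h\psi)+(\pi|w\pi),
\]
and let $\cE=\bigoplus_m\cE_m$. On $\cE_m$, equation (\ref{kg}) reads $D_tu=Ku$, with
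\[
K=K^0+k,\qquad K^0=\begin{pmatrix}0&1\\w^{-1}h&0\end{pmatrix}.
\]
The speed of propagation in $s$ is bounded, so $K^0$ is essentially self-adjoint on $\coinf$ data. Its kernel is trivial, because by (\ref{ground}) an $L^2$ solution of $h\psi=0$ is a multiple of $\varrho$. By (\ref{point}) and Lemma \ref{hardy}, $k$ is bounded on $\cE_m$. Hence $K$ generates a group.

We measure local energy by
\[
N(u)^2=\int s^{-2}\big(|d\psi|^2+s^{-2}|\psi|^2+|\pi|^2\big)\dv .
\]
For $m\neq0$ we have $N(u)\leq C\|u\|_\cE$. For $m=0$ the operator $K$ is self-adjoint, and we only evaluate $N$ on $H^1\oplus L^2$. This subspace is preserved by the resolvent and by the group, whose norm on it is $O(\langle t\rangle)$.

For $u(t)=\e^{\i tK}f$, (\ref{point}) gives
\begin{equation}\label{dE}
\Big|\frac d{dt}\|u\|_\cE^2\Big|=2\Big|\Im\!\int G(d\bar\psi,dk)\psi\Big|\leq CN(u)^2 .
\end{equation}
Therefore $\|\e^{\i tK}\|\leq\e^{c_0|t|}$, with $c_0$ independent of $m$.

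For fixed $m$, the map $\psi\mapsto|dk|\psi$ is compact from the energy space to $L^2$. So $K-K^*$ is compact on $\cE_m$. It follows that the non-real spectrum of $K$ on $\cE_m$ consists of isolated eigenvalues of finite algebraic multiplicity, with $|\Im z|\leq c_0$.

\begin{definition}\label{res}
A number $\lambda\in\rr$ is a \emph{real resonance} of the mode $m$ if there is a solution $\psi\neq0$ of $p(\lambda)\psi=0$, of mode $m$, such that $N(\psi,(\lambda-k)\psi)<\infty$ and, with the same sign in all the ends,
\[
(\p_s\pm\i(\lambda-k))\psi\in L^2(X_j),\qquad\nabla\psi\in L^2(X_j).
\]
\end{definition}

\begin{lemma}\label{rellich}
Assume that the numbers $\lambda-k_j$ are all $\geq0$ or all $\leq0$, and not all zero. Then $\lambda$ is not a real resonance of the mode $m$.
\end{lemma}
The proof is given in the Appendix. In particular every real resonance belongs to $J_m$.

\section{Propagation estimates in the ends}\label{sec3}
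We consider the Dirichlet problem
\begin{equation}\label{dir}
L\psi=g\hbox{ in }\{s>R\},\qquad\psi=0\hbox{ on }\{s=R\},
\end{equation}
for functions of mode $m$. Integrals in space are over $\{s>R\}$. We set
\[
e=\tfrac12\big(w|\cD\psi|^2+|\p_s\psi|^2+|\nabla\psi|^2\big),\qquad e^+=|\cD\psi+\p_s\psi|^2+|\nabla\psi|^2 .
\]

\begin{proposition}\label{far}
Assume (G). If $R$ is large enough, the finite energy solutions of (\ref{dir}) satisfy, for all $m$ and $T>0$,
\begin{equation}\label{farA}
\int e(T)+\int_0^TN(u)^2dt\leq C\int e(0)+C\int_0^T\|sg\|^2dt .
\end{equation}
If $s(|\psi|+|d\psi|+|\pi|)\in L^2$ at $t=0$, then also
\begin{equation}\label{farB}
\int se^+(T)+\int_0^T\!\!\int e^+\,dt\leq C\int(e+se^+)(0)+C\int_0^T\|sg\|^2dt .
\end{equation}
\end{proposition}
\begin{proof}
By density we may assume that the data and $g$ are smooth and compactly supported. Put
\[
a=\cD\psi,\quad b=\p_s\psi,\quad \sj=\Re(\bar ab),\quad G'(\psi)=(\p_sG_s)(d_y\bar\psi,d_y\psi).
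\]
We have $[d,\cD]\psi=-\i\psi\,dk$. By (\ref{point}) and (G2) we obtain, up to divergences on $Y_j$,
\begin{align*}
\Re\bar a(L-V)\psi&=\p_te-\p_s\sj+O(s^{-3}e),\\
\Re\bar b(L-V)\psi&=\p_t(w\sj)-\p_s(e-|\nabla\psi|^2)-\tfrac12G'(\psi)+O(s^{-3}e).
\end{align*}
Multiply these identities by $\alpha(s)\geq0$ and $\beta(s)\geq0$, add and integrate. The boundary term at $s=R$ has the density $\frac12\beta|b|^2\geq0$ and can be dropped:
\begin{multline}\label{mult}
\frac d{dt}\int(\alpha e+\beta w\sj)+\int\Big(\alpha'\sj+\beta'(e-|\nabla\psi|^2)-\tfrac12\beta G'(\psi)\Big)\\
\leq\Re\!\int(\alpha\bar a+\beta\bar b)(g-V\psi)+C\int(\alpha+\beta)s^{-3}e .
\end{multline}

First take $\alpha=4$ and $\beta=2-R/s$. Then $\alpha e+\beta w\sj$ is comparable to $e$ for $R$ large. Since $\beta'\leq\beta/s$, (G1) gives $-\beta G'(\psi)\geq\gamma\beta'|\nabla\psi|^2$. The second integrand in (\ref{mult}) is therefore at least $cRs^{-2}e$. The right hand side is at most
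\[
C\|sg\|^2+C\int(s^{-2}e+s^{-4}|\psi|^2).
\]
Here $c$ and $C$ do not depend on $R$. Hardy's inequality gives $\int s^{-4}|\psi|^2\leq\frac49\int s^{-2}|b|^2$. For $R$ large the errors are absorbed, which proves (\ref{farA}).

Next take $\alpha=\beta=s$. Then $\alpha e+\beta w\sj=\frac12se^++O(e)$, and the second integrand is at least
\[
\tfrac12|a+b|^2+\tfrac12(\gamma-1)|\nabla\psi|^2-Cs^{-2}e .
\]
The right hand side is at most $\frac14\|a+b\|^2+C\|sg\|^2+CN(u)^2$. Together with (\ref{farA}) this proves (\ref{farB}).
\end{proof}

We now fix $R$, and a smooth function $\chi(s)$ equal to $0$ for $s\leq R+1$ and to $1$ for $s\geq R+2$. We set
\[
\|u\|_{\rm loc}^2=\int_{s\leq R+4}\big(|\psi|^2+|d\psi|^2+|\pi|^2\big).
\]
We will study the solutions $u\in\cE_m$ of
\begin{equation}\label{stat}
(K-z)u=(0,g/w),\qquad \supp g\subset\{s\leq R+4\}.
\end{equation}
They satisfy $\pi=(z-k)\psi$ and $p(z)\psi=g$.

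\begin{corollary}\label{rad}
Let $0<\mp\Im z\leq c_0+1$. The solutions of (\ref{stat}) satisfy
\begin{multline}\label{radest}
|\Im z|\,\|u\|_\cE^2+N(u)^2+\sum_j\int_{X_j}|(\p_s\pm\i(z-k))\psi|^2+|\nabla\psi|^2\\
\leq C\big(\|g\|^2+\|u\|_{\rm loc}^2\big).
\end{multline}
\end{corollary}
\begin{proof}
Let $\Im z<0$. The function $\Psi=\e^{\i zt}\chi\psi$ solves (\ref{dir}) with the source $\e^{\i zt}(\chi g+[h,\chi]\psi)$, and its energy tends to $0$ as $t\to-\infty$. Let $\Psi_T$ be the solution with the same source and zero data at $t=-T$. By (\ref{farA}), $\Psi_T(t)\to\Psi(t)$ in energy as $T\to\infty$.

Apply Prop.\ \ref{far} to $\Psi_T$ on $[-T,0]$ and use Fatou's lemma. Each time integral produces the factor $(2|\Im z|)^{-1}$. This gives (\ref{radest}) for $\chi\psi$. The rest of $u$ is controlled by $\|u\|_{\rm loc}$.
\end{proof}

\section{Limiting absorption principle}\label{sec4}
\subsection{Estimates for compactly supported sources}
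\begin{definition}
A compact interval $I\subset\rr$ is \emph{regular} for the mode $m$ if there are $C>0$ and $0<\epsilon_0\leq c_0+1$ such that the solutions of (\ref{stat}) satisfy
\begin{equation}\label{reg}
\|u\|_{\rm loc}\leq C\|g\|\quad\hbox{for }\Re z\in I,\ 0<|\Im z|\leq\epsilon_0 .
\end{equation}
The mode $m$ is \emph{regular} if all compact intervals are regular for it.
\end{definition}
Taking $g=0$ and using (\ref{radest}), we see that the points $z$ in (\ref{reg}) are not eigenvalues. Hence they belong to the resolvent set.

\begin{proposition}\label{fixed}
Assume (G). A compact interval containing no real resonance of the mode $m$ is regular for this mode.
\end{proposition}
\begin{proof}
Otherwise there are solutions of (\ref{stat}) with $z_n\to\lambda\in I$, $\Im z_n$ of fixed sign, $\|u_n\|_{\rm loc}=1$ and $\|g_n\|\to0$. By (\ref{radest}) and elliptic regularity, $\psi_n$ is bounded in $H^2_{\rm loc}$. A subsequence converges in $H^1_{\rm loc}$ to a solution $\psi\neq0$ of $p(\lambda)\psi=0$. By (\ref{radest}) and Fatou's lemma, $\psi$ satisfies the conditions of Def.\ \ref{res}.
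\end{proof}

\begin{proposition}\label{large}
Assume (G), (NT). There are $0<\eta<1$, $m_0\geq1$ and $C$ such that, for all $|m|\geq m_0$, (\ref{reg}) holds with this $C$ and $\epsilon_0=c_0+1$ on
\[
I_m=\{\lambda\in\rr:\dist(\lambda,J_m)\leq\eta|m|\}.
\]
\end{proposition}
\begin{proof}
Otherwise there are solutions of (\ref{stat}) with $\|u_n\|_{\rm loc}=1$, $\|g_n\|\to0$, $|m_n|\to\infty$ and $\dist(\Re z_n,J_{m_n})=o(|m_n|)$. Put $\hbar=|m_n|^{-1}$. Passing to a subsequence we may assume that $\Im z_n<0$ and
\[
\hbar m_n=\ell\in\{\pm1\},\qquad\hbar\Re z_n\to\tau\in\ell\,\overline{\Omega(X)},\qquad\Im z_n\to-\epsilon\leq0 .
\]
Set $\kappa=\tau-\ell\Omega$ and $p_0=G(\xi,\xi)-w\kappa^2$.

\emph{Step 1: a defect measure.} Let $v_n=\psi_n/\hbar$. By (\ref{radest}) and $|m\psi|\leq|\p_\varphi||d\psi|$, the sequences $v_n$ and $\hbar dv_n$ are bounded in $L^2_{\rm loc}$. We have
\begin{equation}\label{semi}
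\hbar^2p(z_n)v_n=\hbar g_n=o(\hbar)\hbox{ in }L^2 .
\end{equation}
No subsequence of $v_n$ tends to $0$ in $L^2(\{s\leq R+5\})$. Indeed (\ref{semi}) and integration by parts would then give $\|u_n\|_{\rm loc}\to0$.

A subsequence of $v_n$ thus has a semiclassical defect measure $\nu$ on $T^*X$, see \cite[Chap.\ 5]{Zw}. It is non-zero, because the bound on $\hbar dv_n$ prevents loss of mass at $|\xi|=\infty$. It is supported in
\[
\Sigma=\{p_0=0,\ \xi(\p_\varphi)=-\ell\}.
\]
On $\Sigma$ we have $\xi\neq0$, hence $\kappa\neq0$. The vector field $Z=-(2w\kappa)^{-1}H_{p_0}$ is tangent to $\Sigma$. Up to rotations, its flow $\Phi_t$ is the flow of the null geodesics with parameters $(\tau,\ell)$, parametrized by $t$. It is complete, since $Zs$ is bounded on $\Sigma$.

The skew-adjoint part of $\hbar^2p(z_n)$ is multiplication by $2\i\hbar\epsilon w\kappa+o(\hbar)$. Pair (\ref{semi}) with ${\rm Op}_\hbar(a)v_n$, where $a\in\coinf(T^*X)$ is real, and take the imaginary part. In the limit we obtain
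\[
\int(H_{p_0}a+4\epsilon w\kappa a)\,d\nu=0 .
\]
Let $\tilde\nu=w|\kappa|\nu$. Since the sign of $\kappa$ is locally constant on $\Sigma$, this says that $\int(Za-2\epsilon a)\,d\tilde\nu=0$. Therefore, for Borel sets $B\subset\Sigma$,
\begin{equation}\label{transport}
\tilde\nu(\Phi_{-t}B)=\e^{2\epsilon t}\tilde\nu(B)\geq\tilde\nu(B),\qquad t\geq0 .
\end{equation}

\emph{Step 2: the flow in the ends.} On $\Sigma$ we have $1\leq|\p_\varphi|w^{1/2}|\kappa|$. So (G2) gives, in $X_j$,
\[
|\Omega-\Omega_j|\leq Cs^{-2}|\kappa|,\qquad|\p_s\Omega|\leq Cs^{-3}|\kappa| .
\]
By the first bound, for $S$ large, either $\Sigma$ does not meet $X_j\cap\{s\geq S\}$, or $\tau\neq\ell\Omega_j$ and $|\kappa|\geq\frac12|\tau-\ell\Omega_j|$ there. Thus $|\kappa|\geq c>0$ on $\Sigma\cap\{s\geq S\}$.

We have $Zs=-\xi_s/(w\kappa)$. At a point of $\Sigma$ with $\xi_s=0$ and $s\geq S$, (G1) and the second bound give
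\[
H_{p_0}\xi_s=-(\p_sG_s)(\xi,\xi)+\p_s(w\kappa^2)\geq(\gamma s^{-1}w-Cs^{-3})\kappa^2>0 .
\]
Along an orbit, $s$ therefore has no local maximum above $S$.

If $s$ were bounded on a backward orbit, the limit set of this orbit would contain a trapped null geodesic, contrary to (NT). Hence for each $S'\geq S$, every backward orbit eventually enters and stays in
\[
\mathcal I(S')=\Sigma\cap\{s\geq S',\ Zs\leq0\}.
\]

\emph{Step 3: the radiation condition.} By (\ref{radest}), $(\hbar\p_s+\i\hbar(z_n-k))v_n$ is bounded in $L^2(X_j)$. Hence $\int_{s\geq S}(\xi_s+\kappa)^2d\nu<\infty$. On $\mathcal I(S)$ we have $\xi_s\kappa\geq0$, so that $(\xi_s+\kappa)^2\geq\kappa^2\geq c|\kappa|$. It follows that $\tilde\nu(\mathcal I(S))<\infty$, and $\tilde\nu(\mathcal I(S'))\to0$ as $S'\to\infty$.

Let $B\subset\Sigma$ be compact and $B_t=\{x\in B:\Phi_{-t}x\in\mathcal I(S')\}$. By (\ref{transport}) and Step 2,
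\[
\tilde\nu(\mathcal I(S'))\geq\tilde\nu(B_t)\to\tilde\nu(B)\quad\hbox{as }t\to\infty .
\]
Letting $S'\to\infty$ we get $\tilde\nu(B)=0$. Thus $\nu=0$, a contradiction.
\end{proof}

By Lemma \ref{rellich} and Props.\ \ref{fixed}, \ref{large}, \emph{every mode with $|m|\geq m_0$ is regular}. For $m=0$, every compact interval not containing $0$ is regular.

\subsection{Resolvent estimates in energy space}
\begin{proposition}\label{window}
Let $m\neq0$ and let $I$ be regular. For $0<|\epsilon|\leq\epsilon_0$ one has
\begin{align}
\sup_{\lambda\in I}\|(K-\lambda-\i\epsilon)^{-1}f\|_\cE&\leq C|\epsilon|^{-1}\|f\|_\cE,\label{kreiss}\\
\int_IN\big((K-\lambda-\i\epsilon)^{-1}f\big)^2d\lambda&\leq C\|f\|_\cE^2 .\label{smooth}
\end{align}
The constant depends on $m$ and $I$ only through the constant in (\ref{reg}). If $m=0$ and $f\in\coinf$, the left hand side of (\ref{smooth}) is bounded uniformly in $\epsilon$.
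\end{proposition}
\begin{proof}
Let $\psi^\infty$ solve (\ref{dir}) with $g=0$ and data $\chi f$. Let $\psi^0$ solve (\ref{kg}) with data $(1-\chi)f$. Choose $\chi_1(s)$ equal to $0$ for $s\leq R+\frac12$ and to $1$ for $s\geq R+1$. Choose $\theta(t)$ equal to $1$ near $0$, with support so small that $\theta\psi^0$ is supported in $\{s\leq R+4\}$. Put
\[
\psi^\flat=\theta\psi^0+\chi_1\psi^\infty,\qquad g=L\psi^\flat=w(2\theta'\cD\psi^0+\theta''\psi^0)+[h,\chi_1]\psi^\infty .
\]
The Cauchy data $u^\flat(t)$ of $\psi^\flat$ satisfy $u^\flat(0)=f$, and $g$ is supported in $\{s\leq R+4\}$. By Lemma \ref{hardy} and (\ref{farA}),
\begin{equation}\label{flat}
\sup_{t\geq0}\|u^\flat\|_\cE^2+\int_0^\infty\big(N(u^\flat)^2+\|g\|^2\big)dt\leq C\|f\|_\cE^2 .
\end{equation}
For $m=0$ and $f\in\coinf$, the left hand side of (\ref{flat}) is finite.

Write $\hat g(z)=\int_0^\infty\e^{-\i zt}g\,dt$ for $\Im z<0$, and similarly $\hat u^\flat(z)$. Then
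\[
\i(K-z)^{-1}f=\hat u^\flat(z)-(K-z)^{-1}(0,\hat g(z)/w).
\]
By (\ref{reg}) and (\ref{radest}), the last term $u'$ satisfies
\[
|\Im z|\,\|u'\|_\cE^2+N(u')^2\leq C\|\hat g(z)\|^2 .
\]
Now (\ref{flat}) gives $\|\hat u^\flat(z)\|_\cE\leq C|\Im z|^{-1}\|f\|_\cE$ and $\|\hat g(z)\|\leq C|\Im z|^{-1/2}\|f\|_\cE$. This proves (\ref{kreiss}). Plancherel's formula and (\ref{flat}) give (\ref{smooth}).
\end{proof}

Away from $J_m$ no information on the geodesics is needed.

\begin{lemma}\label{definite}
Let $m\neq0$, $d=\dist(\Re z,J_m)\geq\eta|m|$ and $0<|\Im z|\leq c_0+1$. Then $z$ is in the resolvent set of $K$ on $\cE_m$, and $\|(K-z)^{-1}\|\leq C|\Im z|^{-1}$.
\end{lemma}
\begin{proof}
We have $d\leq|z-k|\leq Cd$ on $X$. Let $(K-z)u=f=(f_0,f_1)$ and put $\tilde\psi=\psi+(z-k)^{-1}f_0$. Then $\pi=(z-k)\tilde\psi$, so that $\tilde\psi\in L^2$, and
\[
p(z)\tilde\psi=wf_1+h(z-k)^{-1}f_0 .
\]
By (\ref{point}) and Lemma \ref{hardy}, $\|h^{1/2}(z-k)^{-1}f_0\|\leq Cd^{-1}\|f\|_\cE$. With $A=\|h^{1/2}\tilde\psi\|+d\|\tilde\psi\|$ we get
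\[
|(\tilde\psi|p(z)\tilde\psi)|\leq Cd^{-1}A\|f\|_\cE .
\]
The function $\Re z-k$ has a fixed sign. The imaginary part and the real part therefore give
\[
|\Im z|\,d^2\|\tilde\psi\|^2\leq CA\|f\|_\cE,\qquad\|h^{1/2}\tilde\psi\|^2\leq Cd^2\|\tilde\psi\|^2+Cd^{-1}A\|f\|_\cE .
\]
Hence $A\leq C|\Im z|^{-1}\|f\|_\cE$, and the same bound holds for $\|u\|_\cE$. In particular $z$ is not an eigenvalue.
\end{proof}

\section{Boundedness of the dynamics}\label{sec5}
In this section $m\neq0$ is a regular mode. All constants are uniform for $|m|\geq m_0$.

By regularity and Lemma \ref{definite}, the non-real eigenvalues lie in a compact subset of $\mathbb C\setminus\rr$. Their number is therefore finite, and it is zero if $|m|\geq m_0$. Let $\Pi_m$ be the sum of their Riesz projections and $\cE_m^{\rm c}={\rm Ker}\,\Pi_m$. Prop.\ \ref{window} and Lemma \ref{definite} give
\begin{equation}\label{kreiss2}
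\|(K-z)^{-1}f\|_\cE\leq C|\Im z|^{-1}\|f\|_\cE,\qquad f\in\cE_m^{\rm c},\quad0<|\Im z|\leq c_0+1 .
\end{equation}
We also set $\Pi_0=0$ and $\cE_0^{\rm c}=\cE_0$.

\subsection{Functional calculus}
\begin{lemma}\label{linear}
One has $\|\e^{\i tK}f\|_\cE\leq C\langle t\rangle\|f\|_\cE$ for $f\in\cE_m^{\rm c}$.
\end{lemma}
\begin{proof}
For $\epsilon=c_0+1$, Plancherel's formula gives
\[
\int_\rr\|(K-\lambda+\i\epsilon)^{-1}f\|_\cE^2\,d\lambda\leq C\epsilon^{-2}\|f\|_\cE^2 .
\]
By the resolvent identity and (\ref{kreiss2}), this holds for all $0<\epsilon\leq c_0+1$. The Paley-Wiener theorem yields
\[
\int_0^\infty\e^{-2\epsilon t}\|\e^{\i tK}f\|_\cE^2\,dt\leq C\epsilon^{-2}\|f\|_\cE^2 .
\]
For $T\geq1$ take $\epsilon=1/T$, and use the bound $\|\e^{\i tK}\|\leq\e^{c_0|t|}$ on $[T-1,T]$.
\end{proof}

For $\zeta\in\coinf(\rr)$ we can now define on $\cE_m^{\rm c}$
\[
\zeta(K)=\frac1{2\pi}\int\hat\zeta(t)\e^{\i tK}dt .
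\]
If $u(t)=\e^{\i tK}f$, then $\e^{\i tK}\zeta(K)f=\zeta(D_t)u$. If $\zeta(\lambda)=\zeta^0((\lambda-\lambda_0)/d)$, with $d\geq1$ and $\zeta^0$ in a bounded subset of $\coinf(\rr)$, then $\|\zeta(K)\|\leq C$. If $\zeta(0)=1$, then $\zeta(K/n)\to1$ strongly.

\begin{lemma}\label{kato}
Let $\zeta$ be supported in a regular interval $I$. Then, with $C$ as in Prop.\ \ref{window},
\[
\int_\rr N\big(\e^{\i tK}\zeta(K)f\big)^2dt\leq C\sup|\zeta|^2\,\|f\|_\cE^2,\qquad f\in\cE_m^{\rm c}.
\]
The integral is also finite if $m=0$, $f\in\coinf$ and $0\notin\supp\zeta$.
\end{lemma}
\begin{proof}
The Fourier transform of $\e^{-\epsilon|t|}\e^{\i tK}f$ is
\[
\i(K-\lambda+\i\epsilon)^{-1}f-\i(K-\lambda-\i\epsilon)^{-1}f .
\]
By (\ref{smooth}), the estimate holds for $\zeta(D_t)(\e^{-\epsilon|t|}\e^{\i tK}f)$. Let $\epsilon\to0$ and use Fatou's lemma.
\end{proof}

\subsection{The spectrum of definite type}
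\begin{proposition}\label{coercive}
There is $d_1\geq2$ with the following property. Let $d\geq\max(d_1,\eta|m|/2)$ and $f\in\cE_m^{\rm c}$. If the spectrum of $u(t)=\e^{\i tK}f$ lies in $\{\dist(\lambda,J_m)\geq d\}$, then $\|u(t)\|_\cE\leq C\|f\|_\cE$ for all $t$.
\end{proposition}
\begin{proof}
Replacing $f$ by $\zeta(K/n)f$, we may assume that the spectrum of $u$ is compact. Then $u$ is smooth in $t$, with values in the domain of $K$. Fix $\lambda_0\in J_m$, so that $|k-\lambda_0|\leq Cd$.

\emph{Step 1.} We claim that
\begin{equation}\label{L2}
\|\psi(t)\|\leq Cd^{-1}\|u(t)\|_\cE .
\end{equation}
Choose $\omega(\lambda)$ equal to $1$ if $\dist(\lambda,J_m)\geq d$ and to $0$ if $\dist(\lambda,J_m)\leq d/2$, with $\omega^{(n)}=O(d^{-n})$. Since $(D_t-k)\psi=\pi$, we have
\[
\psi=\omega(D_t)(D_t-k)^{-1}\pi .
\]
As a function of $(\lambda-\lambda_0)/d$, the multiplier $d\,\omega(\lambda)/(\lambda-k(x))$ is a symbol of order $-1$, uniformly in $x$. So the convolution kernel of $\omega(D_t)(D_t-k)^{-1}$ is bounded by $C|d\cdot t|^{-1/2}\langle d\cdot t\rangle^{-3}$. By Lemma \ref{linear}, $\|\pi(t-t')\|\leq C\langle t'\rangle\|u(t)\|_\cE$. This gives (\ref{L2}).

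\emph{Step 2.} The function $\e^{-\i\lambda_0t}\psi$ solves (\ref{kg}) with $k$ replaced by $k-\lambda_0$. Its conserved energy is
\[
Q(u)=\|u\|_\cE^2+2\Re\big((k-\lambda_0)\psi\big|w\pi\big).
\]
By (\ref{L2}) it is well defined, and $|Q(u)|\leq C\|u\|_\cE^2$.

\emph{Step 3.} Fix a real Schwartz function $\theta(t)$ with spectrum in $[-1,1]$, $\theta(0)\neq0$ and $\int\theta^2=1$. Put $\Psi=\theta\psi$, so that $(D_t-k)\Psi=\theta\pi-\i\theta'\psi$. By (\ref{L2}) and Lemma \ref{linear},
\[
\int\theta^2\big(\|\pi\|^2+\|(k-\lambda_0)\psi\|^2\big)dt+d^2\int\theta'^2\|\psi\|^2dt\leq C\|f\|_\cE^2 .
\]
Below, $E$ denotes terms bounded by $Cd^{-1}\|f\|_\cE^2$. Pairing $h\psi=w(D_t-k)\pi$ with $\theta^2\psi$ gives
\begin{equation}\label{virial}
\int\theta^2(\psi|h\psi)\,dt=\int\theta^2(\pi|w\pi)\,dt+E .
\end{equation}
Consequently
\[
Q(f)=\int\theta^2Q(u)\,dt=2\Re\!\int\big((D_t-\lambda_0)\Psi\,\big|\,w(D_t-k)\Psi\big)dt+E .
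\]
The spectrum of $\Psi$ is at distance at least $d-1$ from $J_m$. On it we have $(\lambda-\lambda_0)(\lambda-k)\geq c(\lambda-k)^2$. By Plancherel's formula and (\ref{virial}),
\[
Q(f)\geq c\int\theta^2\|u\|_\cE^2\,dt+E\geq(c'-Cd^{-1})\|f\|_\cE^2 .
\]
Thus $Q(f)\geq\frac12c'\|f\|_\cE^2$ if $d_1$ is large. The same inequality applies to $u(t)$. Hence
\[
\tfrac12c'\|u(t)\|_\cE^2\leq Q(u(t))=Q(f)\leq C\|f\|_\cE^2 .\qedhere
\]
\end{proof}

\begin{theorem}\label{bounded}
Assume (G), (NT), and let $m\neq0$ be regular. Then $\e^{\i tK}$ is bounded on $\cE_m^{\rm c}$, uniformly in $t\in\rr$. The bound is uniform for $|m|\geq m_0$.
\end{theorem}
\begin{proof}
Let $d=\max(d_1,\eta|m|/2)$. Choose $\zeta$ equal to $1$ where $\dist(\lambda,J_m)\leq d$, supported where $\dist(\lambda,J_m)\leq2d$, and with $\zeta^{(n)}=O(d^{-n})$. Then $\|\zeta(K)\|\leq C$.

Prop.\ \ref{coercive} applies to $(1-\zeta(K))f$. For $\zeta(K)f$ we integrate (\ref{dE}) in time and use Lemma \ref{kato}. For all but finitely many $m$ we have $\supp\zeta\subset I_m$, so the constants are uniform by Prop.\ \ref{large}.
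\end{proof}

\section{Asymptotic completeness}\label{sec6}
The space of \emph{profiles} is $\cP=\bigoplus_jL^2(\rr\times Y_j)$. For $F=(F_j)\in\cP$ we set
\[
\Theta_t^\pm F=\e^{-t\Omega_j\p_\varphi}F_j(s\mp t,y)\hbox{ on }X_j,\qquad\Theta_t^\pm F=0\hbox{ outside the ends}.
\]
On the mode $m$, the rotation $\e^{-t\Omega_j\p_\varphi}$ is multiplication by $\e^{\i tk_j}$.

\begin{theorem}\label{main}
Assume (G), (NT). The modes $m\neq0$ have no real resonance if and only if the following three statements hold.
\begin{enumerate}
\item[(a)] The non-real spectrum of $K$ on $\cE$ consists of finitely many eigenvalues of finite algebraic multiplicity. We denote by $\Pi$ the sum of their Riesz projections, and set $\cE^{\rm c}={\rm Ker}\,\Pi$.
\item[(b)] There is $C$ such that $\|\e^{\i tK}f\|_\cE\leq C\|f\|_\cE$ for all $t\in\rr$ and $f\in\cE^{\rm c}$.
\item[(c)] There are isomorphisms $S^\pm:\cE^{\rm c}\to\cP$ such that, for $f\in\cE^{\rm c}$, the solution with data $f$ satisfies
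\begin{equation}\label{scatt}
\lim_{t\to\pm\infty}\|\cD\psi(t)-\Theta_t^\pm S^\pm f\|=0,\qquad\lim_{t\to\pm\infty}\|\e^{\i tK}f\|_\cE^2=2\|S^\pm f\|_\cP^2 .
\end{equation}
\end{enumerate}
Without any assumption on resonances, (a), (b) and (c) hold with $\Pi=0$ for the restrictions to the modes $|m|\geq m_0$, and these modes have no real resonance.
\end{theorem}
In particular the scattering operator $S^+(S^-)^{-1}$ is bounded and invertible. Superradiant amplification is thus bounded uniformly in frequency and angular momentum.

\subsection{Existence and completeness of the profiles}
\begin{proposition}\label{profile}
Let $m=0$, or let $m$ be regular. There are isomorphisms $S^\pm$ from $\cE_m^{\rm c}$ onto the profiles of mode $m$ for which (\ref{scatt}) holds.
\end{proposition}
\begin{proof}
Here $m$ is fixed. Let $\cV$ be the linear span of the vectors $\zeta(K)f^0$, where $f^0\in\cE_m^{\rm c}$ is smooth with compact support, $\zeta\in\coinf(\rr)$, and $0\notin\supp\zeta$ if $m=0$. The space $\cV$ is invariant under $K$. It is dense in $\cE_m^{\rm c}$, because $\Pi_m$ has finite rank and $K$ has no kernel on $\cE_0$.

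\emph{Step 1: estimates for $f\in\cV$.} By Lemma \ref{kato}, $\int N(u)^2dt<\infty$. Since $\e^{\i tK}f^0$ is supported in $\{s\leq C\langle t\rangle\}$ and $\hat\zeta$ decays rapidly, $s(|\psi|+|d\psi|+|\pi|)\in L^2$ at $t=0$. Moreover $\|s^{-1}\psi(t)\|$ is bounded. This follows from Lemma \ref{hardy} if $m\neq0$, and from $D_t\psi=\pi$ and $0\notin\supp\zeta$ if $m=0$.

The function $\chi\psi$ solves (\ref{dir}) with the source $[h,\chi]\psi$. By (\ref{farB}), its density $e^+$ satisfies
\begin{equation}\label{eplus}
\sup_{t\geq0}\int se^++\int_0^\infty\!\!\int e^+\,dt<\infty .
\end{equation}
All of this also holds for the time derivatives of $\psi$. It follows that
\begin{equation}\label{tozero}
N(u(t))\to0,\qquad\int e^+(t)\to0\qquad\hbox{as }t\to+\infty .
\end{equation}

\emph{Step 2: the profile.} On $X_j$ put $\Psi=\e^{-\i tk_j}\chi\psi$, extended by $0$ to $\rr\times Y_j$. Write
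\[
(\p_t^2-\p_s^2+P)\Psi=\rho .
\]
By (G2), $\rho$ is the sum of $\e^{-\i tk_j}[h,\chi]\psi$ and of terms bounded by
\[
Cs^{-2}(|\p_t^2\Psi|+|\p_t\Psi|)+Cs^{-3}|\Psi| .
\]
So Step 1 gives $\int_0^\infty\|s\rho\|^2dt<\infty$. Let $T_tF=F(s-t,y)$ and $\Gamma(t)=\frac12T_{-t}(\p_t-\p_s)\Psi(t)$. Then $\Gamma$ is bounded in $L^2$, and $\Gamma'=\frac12T_{-t}(\rho-P\Psi)$.

Let $F$ be supported in $\{s\geq R\}$. By (G1), $G_{s+t}\leq(s/(s+t))^\gamma G_s$, and therefore
\[
\int_0^\infty\big(\|s^{-1}T_tF\|^2+\|\nabla T_tF\|^2\big)dt\leq C\big(\|F\|^2+\|s^{1/2}\nabla F\|^2\big).
\]
For $t_2\geq t_1$ we obtain
\[
\big|(T_{-t_1}F\,|\,\Gamma(t_2)-\Gamma(t_1))\big|^2\leq C\big(\|F\|^2+\|s^{1/2}\nabla F\|^2\big)\int_{t_1}^\infty\big(\|s\rho\|^2+\|\nabla\Psi\|^2\big)dt .
\]
Take $F=\p_t\Psi(t_1)$. The first factor on the right is bounded, by (\ref{eplus}) for $(\p_t-\i k_j)\psi$. By (\ref{tozero}),
\[
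\|T_{-t_1}F-\Gamma(t_1)\|=\tfrac12\|(\p_t+\p_s)\Psi(t_1)\|\to0 .
\]
Hence $(\Gamma(t_1)|\Gamma(t_2)-\Gamma(t_1))\to0$ as $t_1\to\infty$, uniformly in $t_2\geq t_1$. It follows that
\[
0\leq\|\Gamma(t_2)-\Gamma(t_1)\|^2=\|\Gamma(t_2)\|^2-\|\Gamma(t_1)\|^2+o(1).
\]
This shows first that $\|\Gamma(t)\|$ has a limit, and then that $\Gamma(t)$ has a limit $F_j$ in $L^2$.

By (\ref{tozero}), the functions $\p_t\Psi-T_tF_j$, $\p_s\Psi+T_tF_j$ and $\nabla\Psi$ tend to $0$ in $L^2$, and the energy in compact sets tends to $0$. Also $\int|V||\psi|^2\leq CN(u)\|s^{-1}\psi\|\to0$. Thus (\ref{scatt}) holds on $\cV$ with $S^+f=(F_j)$.

The group is bounded on $\cE_m^{\rm c}$ in both time directions. The second limit in (\ref{scatt}) therefore gives
\begin{equation}\label{equiv}
C^{-1}\|f\|_\cE\leq\|S^+f\|_\cP\leq C\|f\|_\cE,
\end{equation}
where $C$ only depends on the bound for the group. By density, $S^+$, (\ref{scatt}) and (\ref{equiv}) extend to $\cE_m^{\rm c}$.

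\emph{Step 3: surjectivity.} Let $H\in\coinf(\rr\times Y_j)$ have mode $m$. For large $t$ put $\tilde\psi=-\e^{\i tk_j}H(s-t,y)$ on $X_j$, and let $\tilde u(t)$ be its Cauchy data. By (G1) and (G2),
\[
\|L\tilde\psi(t)\|+\|\cD\tilde\psi(t)-\Theta_t^+\p_sH\|=O(t^{-2}).
\]
Hence $f=\lim_{t\to\infty}\e^{-\i tK}(1-\Pi_m)\tilde u(t)$ exists. As $\tilde u(t)$ tends weakly to $0$, we have $\Pi_m\tilde u(t)\to0$. Thus $\e^{\i tK}f-\tilde u(t)\to0$, and $S^+f=\p_sH$. These profiles span a dense subspace, and the range of $S^+$ is closed by (\ref{equiv}).
\end{proof}

\subsection{Proof of Thm.\ \ref{main}}
The modes $|m|\geq m_0$ are regular. If there is no real resonance, so are the other modes $m\neq0$, by Prop.\ \ref{fixed}. In both situations (a) follows from (\ref{kreiss2}), (b) from Thm.\ \ref{bounded}, and (c) from Prop.\ \ref{profile} and the uniformity in (\ref{equiv}).

It remains to show that a mode $m\neq0$ on which (a), (b) and (c) hold has no real resonance. Let $\lambda$ and $\psi$ be as in Def.\ \ref{res}, say with the sign $+$, and put $u=(\psi,\pi)$ with $\pi=(\lambda-k)\psi$.

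Assume first that $d\psi$ and $\pi$ are in $L^2$. By Hardy's inequality $u\in\cE_m$. So $u$ is an eigenvector of $K$ with a real eigenvalue, and $u\in\cE_m^{\rm c}$. Since $\Theta_t^+S^+u$ tends weakly to $0$, the first limit in (\ref{scatt}) gives $\pi=0$ and then $S^+u=0$. Hence $u=0$, a contradiction.

Assume now that $u$ has infinite energy. Let $\theta$ be smooth, equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,\infty[$. For $T\geq1$ put
\[
\psi_T=\theta\Big(\frac{t-s}T\Big)\e^{\i\lambda t}\psi .
\]
Its Cauchy data $u_T(t)$ have compact support and vanish at $t=0$. In the ends,
\[
\e^{-\i\lambda t}L\psi_T=\frac{2\theta'}T\big(\p_s+\i w(\lambda-k)\big)\psi+\frac{\theta''}{T^2}(w-1)\psi .
\]
By Def.\ \ref{res} and (G2), $\|L\psi_T(t)\|\leq C/T$. Duhamel's formula and (b) show that $(1-\Pi_m)u_T(2T)$ is bounded as $T\to\infty$.

On the other hand $u_T(2T)=\e^{2\i\lambda T}u$ on $\{s\leq T\}$. So $\|u_T(2T)\|_\cE\to\infty$, and $u_T(2T)/\|u_T(2T)\|_\cE$ tends weakly to $0$. As $\Pi_m$ has finite rank, $\Pi_mu_T(2T)=o(\|u_T(2T)\|_\cE)$. This contradicts the previous bound. \qed

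\subsection{Stability under perturbations}
\begin{theorem}\label{stable}
Let $L$ satisfy (G), (NT), and assume that the modes $m\neq0$ have no real resonance and no non-real eigenvalue. Let $L_n$ satisfy (G) with the same $X$, $\dv$ and $s$, and with constants in (G1), (G2) independent of $n$. Assume that $(w_n,G_n,\Omega_n)\to(w,G,\Omega)$ in $C^1_{\rm loc}$, and that $V_n\to V$ locally uniformly. Then for $n$ large, $L_n$ satisfies (a), (b) and (c) with $\Pi=0$.
\end{theorem}
\begin{proof}
The constants in Lemma \ref{hardy} do not depend on $\varrho$. Hence $c_0$, $R$ and the constant in (\ref{radest}) can be chosen independent of $n$. By (G2), $\Omega_n\to\Omega$ uniformly on $X$.

The proof of Prop.\ \ref{large} remains valid if the operator varies along the contradicting sequence and converges to $L$. The only new terms are commutators of ${\rm Op}_\hbar(a)$ with the differences of the coefficients. They are $o(\hbar)$, since locally $\|[{\rm Op}_\hbar(a),b]\|\leq C\hbar\|b\|_{C^1}$. So Prop.\ \ref{large} holds for $L_n$, $n$ large, with $\eta$ and $m_0$ independent of $n$.

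Fix $0<|m|<m_0$, and let $I=\{\dist(\lambda,J_m)\leq2|m|\}$. For $n$ large, $L_n$ satisfies (\ref{reg}) on $I$ with $\epsilon_0=c_0+1$. Otherwise the proof of Prop.\ \ref{fixed} would produce a real resonance of $L$ or, if the limit of the $z_n$ is not real, an eigenvector of $L$. By Lemma \ref{rellich}, Prop.\ \ref{fixed} and Lemma \ref{definite}, the mode $m$ is then regular for $L_n$ and has no non-real eigenvalue.

The proofs of Thm.\ \ref{bounded} and Prop.\ \ref{profile} use (NT) only through Prop.\ \ref{large}. They therefore apply to $L_n$.
\end{proof}

\section{Examples}\label{sec7}
Consider a metric (\ref{metric}), and choose any invariant density $\dv$ and any invariant function $\varrho>0$. Let $\mathsf n=\mathsf N\,d{\rm vol}_{\mathsf g}/(\varrho^2\dv)$. Then $(\Box+\mu^2)\phi=0$ is equation (\ref{kg}) for $\psi=\varrho\phi$, with
\begin{equation}\label{reduce}
w=\mathsf n\,\mathsf N^{-2},\qquad G=\mathsf n\,\mathsf g^{-1},\qquad V=\varrho^{-1}{\rm div}(G\,d\varrho)+\mu^2\mathsf n .
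\end{equation}
In particular $h\varrho\geq0$. So (G) is only a condition on the ends.

\subsection{Kerr and Kerr-de Sitter space-times}
Let $\Lambda\geq0$, $M>0$ and $a>0$. We set
\begin{gather*}
\sigma=r^2+a^2,\qquad\Delta=\sigma\big(1-\tfrac\Lambda3r^2\big)-2Mr,\qquad\rho^2=r^2+a^2\cos^2\vartheta,\\
b=1+\tfrac\Lambda3a^2,\qquad c=1+\tfrac\Lambda3a^2\cos^2\vartheta .
\end{gather*}
We assume that the parameters are \emph{subextremal}. If $\Lambda>0$, this means that $\Delta$ has four roots $r_n<0<r_-<r_+<r_c$, whose sum is then zero. If $\Lambda=0$, it means that $a<M$. In this case $\Delta$ has two roots $0<r_-<r_+$, we put $r_c=\infty$, and we take $\mu=0$.

On $X=\,]r_+,r_c[\,\times\mathbb S^2$ one has
\begin{multline*}
\rho^2\Box=\frac{b^2}\Delta(\sigma\p_t+a\p_\varphi)^2-\frac{b^2}{c\sin^2\vartheta}(\p_\varphi+a\sin^2\vartheta\,\p_t)^2\\
-\p_r\Delta\p_r-\frac1{\sin\vartheta}\p_\vartheta\,c\sin\vartheta\,\p_\vartheta .
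\end{multline*}
Let $dx=b\sigma\Delta^{-1}dr$, $s=|x|$ for large $|x|$, $\dv=\sin\vartheta\,dx\,d\vartheta\,d\varphi$ and $\varrho=\sigma^{1/2}$. Multiplying $\rho^2(\Box+\mu^2)$ by $\Delta/(b\sigma)^2$ and conjugating by $\varrho$, we obtain (\ref{kg}) with
\begin{gather*}
w=1-\frac{a^2\Delta\sin^2\vartheta}{c\sigma^2},\qquad\Omega=\frac a{w\sigma}\Big(1-\frac\Delta{c\sigma}\Big),\qquad V=\frac{\p_x^2\varrho}\varrho+\frac{\mu^2\rho^2\Delta}{b^2\sigma^2},\\
G=\p_x^2+\frac\Delta{\sigma^2}\hat G,\qquad\hat G=\frac c{b^2}\p_\vartheta^2+\frac{\rho^4}{wc\sigma^2\sin^2\vartheta}\p_\varphi^2 .
\end{gather*}
The limits of $\Omega$ in the two ends are $\Omega_+=a/\sigma(r_+)$ and $\Omega_c=a/\sigma(r_c)$, with $\Omega_c=0$ if $\Lambda=0$.

The absence of superradiant trapping on these space-times is known, see \cite{DRS1,PV}. We include a proof for completeness.

\begin{proposition}\label{check}
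Conditions (G) and (NT) are satisfied.
\end{proposition}
\begin{proof}
(G3) is clear. The tensor $\hat G$ is a dual metric on $\mathbb S^2$. It is smooth in $r$ up to the horizons, and smooth in $1/r$ up to $r=\infty$ if $\Lambda=0$.

At a horizon, $\Delta$ decays exponentially in $s$, $\p_s\log\Delta$ has a negative limit and $|\p_\varphi|=O(\Delta^{-1/2})$. The functions $w-1$, $\Omega-\Omega_j$ and $V$ are smooth multiples of $\Delta$.

At $r=\infty$ we have $s/r\to1$, $s\p_s\log(\Delta/\sigma^2)\to-2$ and $|\p_\varphi|=O(r)$. The functions $w-1$, $\Omega$ and $V$ are symbols of orders $-2$, $-3$ and $-3$. So (G1) and (G2) hold in both cases, with $\gamma=3/2$.

We next show that $\Omega_c\leq\Omega\leq\Omega_+$. Since $a^2\sin^2\vartheta\leq\sigma$ and $\Delta<\sigma$, we have $0<\Omega\leq a/\sigma\leq\Omega_+$. If $\Lambda>0$, the inequality $\Omega\geq\Omega_c$ is equivalent to
\begin{equation}\label{lower}
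c\,(r_c^2-r^2)\geq\sigma^{-1}\Delta\,(r_c^2+a^2\cos^2\vartheta).
\end{equation}
The function $\Delta/\sigma=1-\frac\Lambda3r^2-2Mr/\sigma$ vanishes at $r_+$ and $r_c$. Hence $\Lambda r_c^2<3$, and $r/\sigma$ is larger at $r_+$ than at $r_c$. As $r/\sigma$ has no local minimum for $r>0$, its minimum on $[r_+,r_c]$ is attained at $r_c$. Therefore $\Delta/\sigma\leq\frac\Lambda3(r_c^2-r^2)$. Since $\frac\Lambda3(r_c^2+a^2\cos^2\vartheta)\leq c$, this gives (\ref{lower}).

Consider a null geodesic with $\ell\neq0$ and $\omega=\tau/\ell\in[\Omega_c,\Omega_+]$. It satisfies
\[
\Delta\xi_r^2=b^2\ell^2F(r)-\mathcal K,\qquad F=\frac{(\omega\sigma-a)^2}\Delta,
\]
where
\[
\mathcal K=c\,\xi_\vartheta^2+\frac{b^2\ell^2(1-a\omega\sin^2\vartheta)^2}{c\sin^2\vartheta}
\]
is Carter's constant. It is positive because $a\omega<1$. We have
\[
F'=(\omega\sigma-a)\Delta^{-2}B_\omega,\qquad B_\omega=4\omega r\Delta-(\omega\sigma-a)\Delta' .
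\]
We claim that $B_\omega>0$ on $]r_+,r_c[$. Since $B_\omega$ is affine in $\omega$, it suffices to check the two endpoints. Let $\Lambda>0$. For $\omega=\Omega_+$ we have $\omega\sigma-a>0$ and
\[
\frac{F'}F=\Big(\frac1{r-r_+}-\frac1{r-r_-}\Big)+\Big(\frac2{r+r_+}-\frac1{r-r_n}\Big)+\frac1{r_c-r}>0,
\]
because $-r_n>r_+$. For $\omega=\Omega_c$ we have $\omega\sigma-a<0$ and
\[
\frac{F'}F=\Big(\frac2{r+r_c}-\frac1{r-r_+}-\frac1{r-r_-}\Big)-\frac1{r-r_n}-\frac1{r_c-r}<0 .
\]
If $\Lambda=0$, the first formula holds without the terms containing $r_n$ and $r_c$, and $B_0=a\Delta'>0$. This proves the claim.

Assume that the geodesic is trapped. Its closure in phase space is a compact connected invariant set on which $F>0$. So $F'$ has a fixed sign there. Where $\xi_r=0$, the second derivative of $r$ along the flow has the sign of $F'$. Hence $r$ cannot attain both a maximum and a minimum on this set, a contradiction.
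\end{proof}

Thm.\ \ref{main} therefore applies on Kerr-de Sitter for every mass $\mu$. To exclude resonances and eigenvalues we quote the following mode stability theorem. It is due to Whiting \cite{Wh} and Shlapentokh-Rothman \cite{Sh} for $\Lambda=0$, and to Hintz \cite[Thms.\ 1.1, 1.2]{Hi} for $\Lambda>0$.

\smallskip
\emph{Let $\mu^2\leq\sqrt2\Lambda$, $z\neq0$ and $\Im z\leq0$. The equation $(\Box+\mu^2)\phi=0$ has no non-zero solution $\e^{\i zt}\sigma^{-1/2}\mathsf R(x)\mathsf S(\vartheta,\varphi)$, with $\mathsf S$ smooth of mode $m$, such that $\mathsf R$ is outgoing, that is asymptotic to a multiple of $\e^{-\i(z-k_j)s}$, in both ends.}
\smallskip

\begin{theorem}\label{kds}
Consider a subextremal Kerr or Kerr-de Sitter metric with $a>0$, and let $\mu^2\leq\sqrt2\Lambda$.
\begin{enumerate}
\item The group $\e^{\i tK}$ is uniformly bounded on $\cE$, and there are isomorphisms $S^\pm:\cE\to\cP$ satisfying (\ref{scatt}).
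\item Fix a compact subset of $X$. The same conclusions hold for every smooth invariant metric (\ref{metric}) which equals the given one outside this set and is close enough to it in $C^1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $m\neq0$, and let $\psi$ correspond to a real resonance or a non-real eigenvalue $z$. Complex conjugation combined with $\varphi\mapsto-\varphi$ exchanges $z$ with $\bar z$, and the two signs in Def.\ \ref{res}. We may thus assume that $\Im z\leq0$, and that the sign is $+$ if $z$ is real. In the real case $z$ lies strictly between $m\Omega_c$ and $m\Omega_+$, by Lemma \ref{rellich}. In the non-real case $\psi\in L^2$.

On the mode $m$, the operator $\Delta^{-1}\sigma^2p(z)$ is the sum of a radial operator and an operator $A_z$ on $\mathbb S^2$. The latter is a bounded perturbation of a self-adjoint elliptic operator. By Keldysh's theorem \cite[Chap.\ V, Thm.\ 10.1]{GK}, the root vectors of $A_z^*$ are complete.

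Choose a root vector $\mathsf S'$ of lowest order such that $\mathsf R(x)=(\mathsf S'|\psi(x,\cdot))_{L^2(\mathbb S^2)}$ is not identically zero. Then $\mathsf R$ solves the radial equation associated with an eigenvalue of $A_z$. In each end this equation reads
\[
\mathsf R''+\big((z-k_j)^2+O(s^{-2})\big)\mathsf R=0,\qquad z\neq k_j .
\]
It has two solutions asymptotic to $\e^{\pm\i(z-k_j)s}$. The condition $\psi\in L^2$, or the radiation condition, selects the outgoing one. Multiplying $\mathsf R$ by an eigenfunction of $A_z$ contradicts mode stability.

Now (1) follows from Thm.\ \ref{main}. Statement (2) follows from Thm.\ \ref{stable} and (\ref{reduce}), where we keep $\varrho$ and, up to a constant factor, $\dv$.
\end{proof}

The metrics in (2) are in general not separable. As shown in \cite{ST}, $C^1$-small perturbations of Kerr may have stably trapped null geodesics.

\appendix
\section{Proof of Lemma \ref{rellich}}
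Let $\psi$ be as in Def.\ \ref{res}, say with the sign $+$. Norms are taken in $L^2(Y_j)$, and a prime denotes $\p_s$. Put $\kappa_j=\lambda-k_j$ and $\beta_j(s)=\|\psi'+\i\kappa_j\psi\|$. By (\ref{point}), $\beta_j\in L^2(ds)$.

\emph{Step 1: the fluxes vanish.} By Green's formula, the flux $\Phi_j=-\Im(\psi|\psi')$ does not depend on $s$, and $\sum_j\Phi_j=0$. Moreover
\[
\big|\Phi_j-\kappa_j\|\psi\|^2\big|\leq\beta_j\|\psi\| .
\]
If $\kappa_j=0$, then $\|\psi\|=O(s^{1/2})$ and $\liminf s^{1/2}\beta_j=0$, so that $\Phi_j=0$. If $\kappa_j\neq0$, then $\kappa_j\Phi_j\geq-\beta_j^2/4$ for all $s$, so that $\kappa_j\Phi_j\geq0$. By hypothesis the $\Phi_j$ thus have the same sign, hence they all vanish.

Fix an end with $\kappa=\kappa_j\neq0$. There $|\kappa|\,\|\psi\|\leq\beta_j$, so $\psi$, $\psi'$ and $\nabla\psi$ are in $L^2(X_j)$. Also
\[
\psi''+\kappa^2\psi-P\psi=W\psi,\qquad W=O(s^{-2}).
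\]

\emph{Step 2: $\psi$ vanishes for large $s$.} We use the method of Kato \cite{Ka}. Let
\[
F=\|\psi'\|^2+\kappa^2\|\psi\|^2-\|\nabla\psi\|^2 .
\]
By (G1), for large $s$,
\[
(sF)'\geq\|\psi'\|^2+\kappa^2\|\psi\|^2-Cs^{-1}\|\psi\|\|\psi'\|\geq0 .
\]
Since $F$ is integrable, $F\leq0$ for large $s$.

For $n\geq1$ put $\theta=ns^{3/5}$, $v=\e^\theta\psi$ and
\[
F_n=\|v'\|^2+(\kappa^2+\theta'^2-s^{-3/4})\|v\|^2-\|\nabla v\|^2 .
\]
We have $v''=2\theta'v'+(\theta''-\theta'^2-\kappa^2+W+P)v$ and $s\theta''=-\frac25\theta'$. Using (G1) we obtain
\begin{multline*}
(sF_n)'\geq(1+4s\theta')\|v'\|^2+\big(\kappa^2+\tfrac15\theta'^2-\tfrac14s^{-3/4}\big)\|v\|^2\\
-\big(\tfrac45\theta'+Cs^{1/4}\big)\|v\|\|v'\| .
\end{multline*}
Now $\frac45\theta'\|v\|\|v'\|\leq\frac15\theta'^2\|v\|^2+\frac45\|v'\|^2$ and $s\theta'\geq\frac35s^{3/5}$. Hence $(sF_n)'\geq0$ for $s\geq S$, with $S$ independent of $n$. On the other hand
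\[
\e^{-2\theta}F_n=F+\theta'(\|\psi\|^2)'+(2\theta'^2-s^{-3/4})\|\psi\|^2 .
\]
Assume that $\psi(s_1,\cdot)\neq0$ for some $s_1\geq S$. Then $F_n(s_1)>0$ for $n$ large, and so $F_n>0$ on $[s_1,\infty[$. Since $F\leq0$ and $\theta'^2=O(s^{-4/5})$, we get $(\|\psi\|^2)'>0$ for all large $s$. This contradicts $\psi\in L^2(X_j)$.

Thus $\psi$ vanishes on an open set. The operator $p(\lambda)$ is elliptic of second order and $X$ is connected, so $\psi=0$ by unique continuation \cite{Ar}. \qed

\begin{thebibliography}{GGH2}
\bibitem[Ar]{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957).
\bibitem[Ba]{Ba} A. Bachelot, \emph{Superradiance and scattering of the charged Klein-Gordon field by a step-like electrostatic potential}, J. Math. Pures Appl. 83 (2004).
\bibitem[Bu]{Bu} N. Burq, \emph{Semi-classical estimates for the resolvent in nontrapping geometries}, Int. Math. Res. Not. (2002).
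\bibitem[DR1]{DR1} M. Dafermos, I. Rodnianski, \emph{A proof of the uniform boundedness of solutions to the wave equation on slowly rotating Kerr backgrounds}, Invent. Math. 185 (2011).
\bibitem[DR2]{DR2} M. Dafermos, I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics (2010).
\bibitem[DRS1]{DRS1} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).
\bibitem[DRS2]{DRS2} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{A scattering theory for the wave equation on Kerr black hole exteriors}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[GGH1]{GGH1} V. Georgescu, C. G\'erard, D. H\"afner, \emph{Resolvent and propagation estimates for Klein-Gordon equations with non-positive energy}, J. Spectr. Theory 5 (2015).
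\bibitem[GGH2]{GGH2} V. Georgescu, C. G\'erard, D. H\"afner, \emph{Asymptotic completeness for superradiant Klein-Gordon equations and applications to the De Sitter Kerr metric}, J. Eur. Math. Soc. 19 (2017).
\bibitem[GK]{GK} I. Gohberg, M. Krein, \emph{Introduction to the theory of linear nonselfadjoint operators}, AMS (1969).
\bibitem[Hi]{Hi} P. Hintz, \emph{Mode stability for the Klein-Gordon equation on subextremal Kerr-de Sitter spacetimes}, arXiv:2608.25868.
\bibitem[Ka]{Ka} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959).
\bibitem[Ma]{Ma} G. Mavrogiannis, \emph{Boundedness and Morawetz estimates on subextremal Kerr-de Sitter}, arXiv:2503.22077.
\bibitem[Mo]{Mo} G. Moschidis, \emph{Superradiant instabilities for short-range non-negative potentials on Kerr spacetimes and applications}, arXiv:1608.02041.
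\bibitem[PV]{PV} O. Petersen, A. Vasy, \emph{Stationarity and Fredholm theory in subextremal Kerr-de Sitter spacetimes}, SIGMA 20 (2024).
\bibitem[Sh]{Sh} Y. Shlapentokh-Rothman, \emph{Quantitative mode stability for the wave equation on the Kerr spacetime}, Ann. Henri Poincar\'e 16 (2015).
\bibitem[ST]{ST} Y. Shlapentokh-Rothman, M. Tohaneanu, \emph{Boundedness for the wave equation on $C^1$ stationary axisymmetric perturbations of Kerr}, arXiv:2511.08751.
\bibitem[Wh]{Wh} B. Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. 30 (1989).
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, AMS (2012).
\end{thebibliography}
\end{document}
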